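\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}

\title{A one-particle formula for the spectral gap of zero-range networks via Stein kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a universal factor, the spectral gap of every zero-range process with nondecreasing concave rates. The rates may vary arbitrarily from site to site, and neither the routing matrix nor the number of particles is restricted. The gap is comparable to that of a single random walk, whose speed at each site is the mean rate of the site divided by the variance of its occupancy. This covers closed Jackson networks of single- and multi-server queues and the rate-one process on non-regular graphs, condensed regimes included. The proof rests on the representation of the Stein kernel through Hoeffding's covariance kernel, which yields a one-sided inequality valid simultaneously for sites of all sizes. We also obtain a lattice inequality of Kannan--Lov\'asz--Simonovits type and work out several examples.
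\end{abstract}

\section{Introduction}

A recurring problem in the study of interacting particles is to decide how slowly a system with a conservation law relaxes. Spectral gap estimates for such systems are needed in hydrodynamic limits and fluctuation theory, and also in the analysis of queueing networks and sampling algorithms.

The model answer is Aldous' conjecture, proved in \cite{CLR}: on any weighted graph, the interchange process has the same gap as a single particle. We consider the corresponding question for the zero-range process \cite{Spitzer}, known in queueing theory as the closed Jackson or Gordon--Newell network \cite{GN}. Let $V$ be a set of $n\ge2$ sites and $P$ an irreducible stochastic matrix on $V$, with invariant law $\pi$. A site $x$ holding $k$ particles emits one at rate $r_x(k)$ and routes it according to $P$. With $m\ge1$ particles, the state space is $\Omega_m=\{\eta\in\N^V:\sum_x\eta_x=m\}$, where $\N=\{0,1,\dots\}$. The invariant law and the Dirichlet form are
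\begin{equation}\label{eq:model}
\mu_m(\eta)\propto\prod_{x}\prod_{k=1}^{\eta_x}\frac{\pi(x)}{r_x(k)},\qquad
\cE(f)=\frac12\sum_{x,y}P(x,y)\,\mu_m\Big[r_x(\eta_x)\big(f(\eta-\delta_x+\delta_y)-f(\eta)\big)^2\Big].
\end{equation}
The quantity of interest is
\[
\lambda=\lambda(P,r,m)=\min_{f\text{ nonconstant}}\frac{\cE(f)}{\Var_{\mu_m}[f]}.
\]
This is the spectral gap of the process when $P$ is reversible, and the gap of its additive symmetrization in general.

Sharp estimates have mostly concerned identical sites and doubly stochastic $P$. Lipschitz rates that grow linearly are treated in \cite{LSV,Caputo}. Morris \cite{Morris} solves the constant-rate case on the complete graph and the torus, and Nagahata \cite{Nagahata} treats the rates $k^\gamma$. Unbounded sublinear rates at bounded density are studied in \cite{Tran}; see \cite[Section 12.4]{Seth} for a recent account. For site-dependent rates on the complete graph, \cite{BCDP} gives $\lambda\ge\inf_{x,k}(r_x(k+1)-r_x(k))$, a bound which vanishes as soon as one site has finitely many servers. The closest work to ours is that of Hermon and Salez \cite{HS}, who set out to find an analogue of Aldous' reduction and proved the following.

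\begin{thm}[Hermon--Salez]\label{thm:HS}
Let $\lambda(P)$ be the Poincar\'e constant of $P$ and let $\Pi(x,y)=\pi(y)$. Then $\lambda(P,r,m)\ge\lambda(P)\,\lambda(\Pi,r,m)$. If $P$ is doubly stochastic and $r_x(k)=1$ for all $x$ and all $k\ge1$, then $\lambda(P,r,m)$ is within universal factors of $\lambda(P)(1+m/n)^{-2}$.
\end{thm}

This theorem takes the many-particle quantity $\lambda(\Pi,r,m)$ as an input. Moreover, when the sites differ, the product of the two gaps need not have the right order, because geometry and kinetics no longer decouple. Such heterogeneity is typical of queueing networks, and it produces condensation in disordered systems \cite{Evans,KF}. It is already present for the rate-one process on a non-regular graph. To our knowledge the order of the gap on a general network has remained unknown even in that case.

Our approach comes from the work of Ernst, Reinert and Swan \cite{ERS}. They write the inverse Stein operator of a univariate law as a sum against Hoeffding's positive kernel. Applying the Cauchy--Schwarz inequality with a freely chosen weight, they obtain variance bounds in the manner of Klaassen \cite{Klaassen}. The gist of its use here is easiest to describe for single servers. A Bochner identity reduces the gap to the rate at which a given site $x$ becomes empty. As long as $x$ is busy, it feeds the other sites faster than in equilibrium. Those sites would then accumulate more particles than the system contains, unless they pay a price in energy to stay low. The Stein kernel measures this price site by site. Its monotonicity, which we read off the representation of \cite{ERS}, makes the estimate uniform over sites of all sizes.

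Our results fall under two headings.
\begin{itemize}
\item \emph{The spectral gap.} For all nondecreasing concave rates, all $P$ and all $m$, the gap $\lambda$ is within universal factors of the gap of one random walk on $V$ (Theorem \ref{thm:main}). The walk jumps from $x$ to $y$ at rate
\[
\frac{\E[r_x(X_x)]}{\Var[X_x]}\,P(x,y),
\]
where $(X_x)$ has the product invariant law with total mean $m$. Concave rates include $1$, $\min(k,s)$, $k^\gamma$ for $0<\gamma\le1$, and their positive multiples, mixed in any way across the network.
\item \emph{Variance inequalities.} Under $\mu_m$, the variance of any function is at most a universal multiple of the mean variance of its linearizations (Corollary \ref{cor:KLS}). This is a lattice counterpart of the Kannan--Lov\'asz--Simonovits inequality, recently proved for log-concave densities on $\R^n$ (see \cite{BKL}) and studied for continuous conservative systems in \cite{BM}. We do not use the continuous result.
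\end{itemize}

Section \ref{sec:site} deals with one site and ends with the one-sided inequality. Section \ref{sec:var} proves lower and upper variance bounds and combines them. Section \ref{sec:walk} evaluates the formula in examples and discusses its scope. Two elementary lemmas are proved in Appendix \ref{app}. The letters $c,C$ denote positive universal constants which may change from line to line, and $\asymp$ means equality up to such constants.

\section{Stein kernels of a single site}\label{sec:site}

Write $\Delta f(k)=f(k+1)-f(k)$. All rate functions in this paper satisfy the following condition.

\medskip
\noindent\textbf{Assumption A.} The function $g:\N\to[0,\infty)$ has $g(0)=0<g(1)$, and $\Delta g$ is nonnegative and nonincreasing.
\medskip

In this section $g$ satisfies Assumption A and $\sup g>1$. We extend $g$ to $[0,\infty)$ by linear interpolation. Let $X$ have the law
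\[
p(k)\propto\frac1{g(1)\cdots g(k)},\qquad k\in\N,
\]
with mean $\rho$ and variance $\sigma^2$. This law is log-concave and has exponential tails. Since $g(k)p(k)=p(k-1)$, we have $\E[g(X)f(X)]=\E[f(X+1)]$, and in particular $\E[g(X)]=1$.

\subsection{Representation of the Stein kernel}

\begin{defn}[Weights and the Stein kernel]
For $h$ of at most polynomial growth, put
\[
w_h(k)=\frac{\Cov\big[h(X),\I[X>k]\big]}{p(k)}.
\]
The \emph{Stein kernel} is $\tau=w_{\mathrm{Id}}$, and \emph{Hoeffding's kernel} is $K(j,k)=\Pb(X\le j\wedge k)\,\Pb(X>j\vee k)$.
\end{defn}

Up to sign, $h\mapsto w_h$ is the inverse Stein operator of \cite{ERS}, from which the next lemma is taken.

\begin{lma}[Representation formula]\label{lem:rep}
For $f,h$ of at most polynomial growth,
\[
w_h(k)=\frac1{p(k)}\sum_jK(k,j)\Delta h(j),\qquad \Cov[f(X),h(X)]=\E[w_h(X)\Delta f(X)].
\]
Moreover $w_g\equiv1$.
\end{lma}

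\begin{proof}
Expand $f(X)=f(0)+\sum_k\Delta f(k)\I[X>k]$, and likewise $h$. The covariance of $\I[X>j]$ and $\I[X>k]$ is $K(j,k)$, which gives both identities. Finally, $\Cov[g(X),\I[X>k]]=\Pb(X\ge k)-\Pb(X>k)=p(k)$.
\end{proof}

The identity $w_g\equiv1$ is the discrete form, given in \cite{ERS}, of a formula of Menz and Otto \cite{MO}. It turns concavity of $g$ into monotonicity of $\tau$.

\begin{prop}[Monotonicity]\label{prop:mono}
The Stein kernel is nondecreasing. In particular $\sigma^2\ge\rho$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:rep},
\[
\frac1{\tau(k)}=\frac{w_g(k)}{\tau(k)}=\frac{\sum_jK(k,j)\Delta g(j)}{\sum_jK(k,j)}.
\]
The ratio $K(k+1,j)/K(k,j)$ equals a constant smaller than $1$ for $j\le k$ and a constant larger than $1$ for $j>k$. Hence the probability measure proportional to $K(k,\cdot)$ increases stochastically with $k$. As $\Delta g$ is nonincreasing, so is $1/\tau$. For the last claim, $\sigma^2=\E[\tau(X)]\ge\tau(0)=\rho$.
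\end{proof}

\begin{exm}[One server, infinitely many servers]\label{ex:geo}
If $g(k)=1/u$ for $k\ge1$, with $0<u<1$, then $X$ is geometric, with $\rho=u/(1-u)$, $\sigma^2=u/(1-u)^2$ and $\tau(k)=\rho(k+1)$. If $g(k)=k/\rho$, then $X$ is Poisson and $\tau\equiv\rho=\sigma^2$.
\end{exm}

\subsection{Size estimates}\label{sec:size}

We use two known facts \cite{BMM} about the largest atom $M(Y)=\max_k\Pb(Y=k)$ of an integer random variable:
\begin{equation}\label{eq:BMM}
\Var[Y]\ge\frac{M(Y)^{-2}-1}{12}\ \text{ always},\qquad
M(Y)\le\frac{2}{\sqrt{1+4\Var[Y]}}\ \text{ if $Y$ is log-concave}.
\end{equation}
The next two lemmas are proved in Appendix \ref{app}.

\begin{lma}[Behaviour near the mean]\label{lem:size}
Let $k_0=\lfloor\rho\rfloor$. Then:
\begin{enumerate}
\item[(i)] $\Pb(X\ge k_0)\ge1/e$ and $p(k_0)\ge c/(1+\sigma)$;
\item[(ii)] $\tau(k)\le C\sigma^2$ for $k\le k_0$, and $\E[\tau(X)^2]\le C\sigma^4$;
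\item[(iii)] $1/g(1)\ge\min(\sigma^2,6)/12$;
\item[(iv)] $1\le g(\rho)\le1+C/(1+\sigma)$.
\end{enumerate}
\end{lma}

For $1\le\gamma<\sup g$, the function $g/\gamma$ satisfies the same hypotheses as $g$. Its law is proportional to $\gamma^kp(k)$. Denote the mean and variance of this law by $\rho_\gamma$ and $\sigma_\gamma^2$.

\begin{lma}[Tilting]\label{lem:tilt}
There are universal constants $c_0,C_0>0$ such that:
\begin{enumerate}
\item[(i)] $\rho_\gamma\ge\rho+(\gamma-1)\sigma^2$ for $1\le\gamma<\sup g$;
\item[(ii)] if $1\le\gamma\le1+c_0/(1+\sigma)$, then $\gamma<\sup g$ and $\sigma_\gamma^2\le2\sigma^2$;
\item[(iii)] $g(\rho+s\sigma^2)\le(1+s)\big(1+C_0/(1+\sigma)\big)$ for all $s\ge0$.
\end{enumerate}
\end{lma}

\subsection{A one-sided inequality}

For $t\ge0$ and a finitely supported measure $\omega\ge0$ on $\N$, of total mass $|\omega|$, define
\[
I_t(\omega)=\sum_{k\ge0}\Big((1+t)\sqrt{\omega(k)}-\sqrt{g(k+1)\,\omega(k+1)}\Big)_+^2.
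\]
This is a one-sided version of the Donsker--Varadhan energy of $\omega$ for the queue with arrival rate $(1+t)^2$ and service rates $g$. The following bound is a one-sided transportation--information inequality in the sense of \cite{GLWY}. Its two-sided version is false for the geometric law.

\begin{lma}[Cost of lowering the mean]\label{lem:zero}
If $|\omega|=1$, then $\sum_k(k-\rho)\omega(k)\ge-C\sigma^2\sqrt{I_0(\omega)}$.
\end{lma}

\begin{proof}
Put $u=\sqrt{\omega/p}$, so that $\E[u(X)^2]=1$ and $I_0(\omega)=\E[(-\Delta u(X))_+^2]$. Let $v(k)=u(k)$ for $k\le k_0$ and $v(k)=\min_{k_0\le j\le k}u(j)$ for $k\ge k_0$. Then $v\le u$, the two functions differ only where $k>\rho$, and $(-\Delta v)_+\le(-\Delta u)_+$. By Lemma \ref{lem:rep} and the Cauchy--Schwarz inequality,
\[
\E[(X-\rho)u^2]\ge\E[(X-\rho)v^2]=\E[\tau\,\Delta(v^2)]\ge-2\E[\tau v(-\Delta v)_+]\ge-2\sqrt{\E[\tau^2v^2]\,I_0(\omega)}.
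\]
It remains to show that $\E[\tau^2v^2]\le C\sigma^4$. On $\{X<k_0\}$ we use $\tau\le C\sigma^2$. On $\{X\ge k_0\}$ the function $\tau^2$ is nondecreasing and $v^2$ is nonincreasing, so they are negatively correlated given this event. Hence, by Lemma \ref{lem:size},
\[
\E[\tau^2v^2;X\ge k_0]\le\frac{\E[\tau^2]\,\E[v^2]}{\Pb(X\ge k_0)}\le C\sigma^4.\qedhere
\]
\end{proof}

We now raise the arrival rate. It is essential below that $t$ is not restricted in terms of $\sigma$.

\begin{prop}[Response to an excess of arrivals]\label{prop:response}
There are universal constants $c_1,C_1>0$ such that, for all $t>0$ and all $\omega$,
\[
\sum_k(k-\rho)\,\omega(k)\ \ge\ \sigma^2\Big(c_1t|\omega|-C_1\sqrt{|\omega|\,I_t(\omega)}\Big).
\]
\end{prop}

\begin{proof}
By homogeneity we may assume $|\omega|=1$. Write $I=I_t(\omega)$, and write the mean of $\omega$ as $\rho+\delta\sigma^2$. Let $\gamma=\min\{(1+t)^2,\,1+c_0/(1+\sigma)\}$. The functional $I_0(\omega)$ formed with $g/\gamma$ in place of $g$ is at most $I$. So Lemma \ref{lem:zero} for $g/\gamma$ gives $\rho+\delta\sigma^2\ge\rho_\gamma-C\sigma_\gamma^2\sqrt I$, and Lemma \ref{lem:tilt}(i),(ii) yields
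\[
\delta\ge\min\{2t,\,c_0/(1+\sigma)\}-C\sqrt I.
\]
This proves the claim when $t\le4C_0/(1+\sigma)$. It also proves it when $\sqrt I\ge t/2$, since then $\delta\ge t-(C+2)\sqrt I$.

Suppose that neither condition holds. The triangle inequality in $\ell^2$ gives
\[
\Big(\sum_kg(k)\omega(k)\Big)^{1/2}\ge1+t-\sqrt I\ge1+t/2.
\]
By Jensen's inequality and Lemma \ref{lem:tilt}(iii),
\[
(1+t/2)^2\le g(\rho+\delta\sigma^2)\le(1+\delta_+)(1+t/4).
\]
Therefore $\delta\ge t/2$.
\end{proof}

\section{Variance inequalities and the spectral gap}\label{sec:var}

We return to the network, with every $r_x$ satisfying Assumption A. For $0<z<\min_x\sup r_x/\pi(x)$, put $g_x=r_x/(z\pi(x))$. Let the $X_x$ be independent, with the laws $p_x$ associated with $g_x$, means $\rho_x$ and variances $\sigma_x^2$. As $z$ runs through its range, $\sum_x\rho_x$ increases continuously from $0$ to $\infty$. We fix $z$ by the condition
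\begin{equation}\label{eq:z}
\sum_x\rho_x=m.
\end{equation}
Note that $\E[r_x(X_x)]=z\pi(x)$.

For nonempty $A\subset V$, let $q_A$ be the law of $\sum_{x\in A}X_x$ and let $D_A=\sum_{x\in A}\sigma_x^2$. Write $q=q_V$ and $D=D_V$. Then $D\ge m\ge1$ by Proposition \ref{prop:mono}, and $\mu_j(\eta)=\prod_xp_x(\eta_x)/q(j)$ for every $j$. For $a\in\R^V$ define
\[
Q(a)=\sum_x\sigma_x^2(a_x-\bar a)^2=\sum_{\{x,y\}}\frac{\sigma_x^2\sigma_y^2}{D}(a_x-a_y)^2,\qquad\bar a=\frac1D\sum_x\sigma_x^2a_x.
\]
The gradient of $f:\Omega_j\to\R$ at $\zeta\in\Omega_{j-1}$ is the vector $\nabla f(\zeta)=(f(\zeta+\delta_x))_{x\in V}$.

\begin{lma}[Merged sites]\label{lem:merge}
Put $g_A(k)=q_A(k-1)/q_A(k)$, with $g_A(0)=0$. Then $g_A$ is nondecreasing and $g_A(k)/k$ is nonincreasing for $k\ge1$. Moreover $q(m)\ge c/\sqrt D$, and $\varphi:=g_V(m)$ satisfies $1/2\le\varphi\le C$.
\end{lma}

\begin{proof}
Convolution preserves log-concavity, so $g_A$ is nondecreasing. Each sequence $k!\,p_x(k)$ is log-convex, because $k/g_x(k)$ is nondecreasing. Binomial convolution preserves log-convexity \cite{DP}. Hence $k!\,q_A(k)$ is log-convex, which is the second claim.

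Let $S=\sum_xX_x$, whose mean is the integer $m$. By Jensen's inequality and the Gaussian upper bound on entropy,
\[
\log q(m)\ge\E[\log q(S)]\ge-\tfrac12\log\big(2\pi e(D+\tfrac1{12})\big).
\]
With \eqref{eq:BMM} this also gives $\varphi\le C$. Finally, $1=\E[g_V(S)]\le\varphi\,\E[\max(1,S/m)]\le2\varphi$.
\end{proof}

We begin with the lower bound, for which linear functions suffice.

\begin{prop}[Lower variance bound]\label{prop:lower}
For all $a\in\R^V$, we have $\Var_{\mu_m}[\sum_xa_x\eta_x]\ge c\,Q(a)$.
\end{prop}

\begin{proof}
Let $A,B$ partition $V$, with $0<D_A\le D_B$, and let $N=\sum_{x\in A}\eta_x$. We first show that
\begin{equation}\label{eq:cut}
\Var_{\mu_m}[N]\asymp D_A.
\end{equation}
Since $D_B\ge D/2$, Lemma \ref{lem:merge} and \eqref{eq:BMM} give
\[
\mu_m(N=k)=\frac{q_A(k)\,q_B(m-k)}{q(m)}\le Cq_A(k).
\]
This proves the upper bound in \eqref{eq:cut}. It also gives $M(N)\le C/\sqrt{D_A}$, so the lower bound follows from \eqref{eq:BMM} once $D_A$ exceeds a universal constant.

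For the remaining values of $D_A$, it suffices by \eqref{eq:BMM} to find a neighbour of a mode $k^*$ of $N$ whose probability is at least $c\min(D_A,1)M(N)$. Consider the ratios
\[
R_k=\frac{\mu_m(N=k+1)}{\mu_m(N=k)}=\frac{g_B(m-k)}{g_A(k+1)}.
\]
If $0<k^*<m$, Lemma \ref{lem:merge} gives $R_{k^*}\ge R_{k^*-1}/4\ge1/4$. If $k^*=0$, note that $g_B(m)\ge\mu_m[g_B(m-N)]=\varphi\ge1/2$. Hence, by Lemma \ref{lem:size}(iii),
\[
R_0\ge\frac1{2g_A(1)}=\frac12\sum_{x\in A}\frac1{g_x(1)}\ge c\min(D_A,1).
\]
If $k^*=m$, exchange the roles of $A$ and $B$. This proves \eqref{eq:cut}.

For $x\ne y$, put $s_{xy}=-\Cov_{\mu_m}[\eta_x,\eta_y]$. These numbers are nonnegative, as in Efron's theorem \cite{Efron}. This is clear if $n=2$. Otherwise, given $\eta_x=k$, the law of $\eta_y$ is proportional to $p_y(\cdot)\,q_{V\setminus\{x,y\}}(m-k-\cdot)$, and by log-concavity it decreases stochastically in $k$. Since $\sum_x\eta_x$ is constant,
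\[
\Var_{\mu_m}\Big[\sum_xa_x\eta_x\Big]=\sum_{\{x,y\}}s_{xy}(a_x-a_y)^2.
\]
By \eqref{eq:cut}, the weighted graph $(s_{xy})$ has degrees $\sum_ys_{xy}\le C\sigma_x^2$, and each cut $(A,B)$ has weight at least $c\min(D_A,D_B)$.

We finish with Cheeger's argument. Translate $a$ so that $0$ is a median for the weights $\sigma_x^2$, and let $b$ be $a_+$ or $a_-$. Summing the cut bound over the level sets of $b^2$,
\[
c\sum_x\sigma_x^2b_x^2\le\sum_{\{x,y\}}s_{xy}|b_x^2-b_y^2|\le\Big(\sum_{\{x,y\}}s_{xy}(b_x-b_y)^2\Big)^{1/2}\Big(C\sum_x\sigma_x^2b_x^2\Big)^{1/2}.
\]
Hence $\sum s_{xy}(b_x-b_y)^2\ge c\sum\sigma_x^2b_x^2$. Adding the results for $a_+$ and $a_-$ gives $\sum s_{xy}(a_x-a_y)^2\ge c\sum\sigma_x^2a_x^2\ge cQ(a)$.
\end{proof}

For the upper bound we use a mean-field process in which each site is weighted by its variance. On $\Omega_j$, let
\[
Lf(\eta)=\sum_{x,y}\frac{\sigma_x^2\sigma_y^2}{D}\,g_x(\eta_x)\big(f(\eta-\delta_x+\delta_y)-f(\eta)\big).
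\]
For $\xi\in\Omega_{j-1}$, the quantity
\begin{equation}\label{eq:W}
W_j(\xi)=\mu_j(\xi+\delta_y)\,g_y(\xi_y+1)=\frac1{q(j)}\prod_xp_x(\xi_x)
\end{equation}
does not depend on $y$. So $L$ is reversible for $\mu_j$, with Dirichlet form
\[
\cD_j(f)=\sum_{\xi\in\Omega_{j-1}}W_j(\xi)\,Q(\nabla f(\xi)),
\]
where $\Omega_{-1}=\emptyset$. Note that $W_m=\varphi\,\mu_{m-1}$.

The next proposition is the main step. It bounds from below the rate at which one additional particle leaves the site $x$.

\begin{prop}[Escape rate]\label{prop:escape}
Suppose that $\sigma_x^2\le D/2$, and put $U_x(k)=\sigma_x^2\Delta g_x(k)$. Then, for all $G:\Omega_{m-1}\to\R$,
\[
\cD_{m-1}(G)+\mu_{m-1}\big[U_x(\zeta_x)G(\zeta)^2\big]\ge c\,\mu_{m-1}[G^2].
\]
\end{prop}

\begin{proof}
We drop the index $x$ from $g_x,p_x,\rho_x,\sigma_x,U_x$, and write $W=W_{m-1}$. Normalize $G$ so that $\nu=G^2\mu_{m-1}$ is a probability measure, and let $\kappa$ be the left-hand side. We must show that $\kappa\ge c$. Functions on $\N$ are evaluated at $\zeta_x$ when integrated against $\nu$. In particular $\nu[U]\le\kappa$.

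\medskip
\noindent\emph{Step 1: an inequality with a free weight.} Let $t>0$ and $\beta:\N\to[0,1]$. Set $\beta(-1)=0$ and define the defect
\[
\chi(i)=\Big((1+t)\beta(i)-\sqrt{g(i)}\,\beta(i-1)\Big)_+.
\]
We claim that
\begin{equation}\label{eq:free}
\nu[\beta^2]\le\frac{C}{(\sigma t)^2}\big(\kappa+\sigma^2\nu[\chi^2]\big)
\qquad\text{provided }\ \rho-1-i\le\tfrac12c_1t\sigma^2\ \text{ whenever }\beta(i)>0.
\end{equation}
For $y\ne x$, put
\[
\omega_y(k)=\nu\big[\beta(\zeta_x)^2\,\I[\zeta_y=k]\big],\qquad
\cD_{xy}=\sum_{\xi\in\Omega_{m-2}}W(\xi)\big(G(\xi+\delta_x)-G(\xi+\delta_y)\big)^2.
\]
By \eqref{eq:W},
\begin{align*}
\sum_{\xi:\,\xi_y=k}W(\xi)\beta(\xi_x)^2G(\xi+\delta_y)^2&=g_y(k+1)\,\omega_y(k+1),\\
\sum_{\xi:\,\xi_y=k}W(\xi)\beta(\xi_x)^2G(\xi+\delta_x)^2&=\nu\big[g(\zeta_x)\beta(\zeta_x-1)^2\,\I[\zeta_y=k]\big].
\end{align*}
By the triangle inequality, $(1+t)\sqrt{\omega_y(k)}$ exceeds the square root of the second line by at most $\nu[\chi^2\,\I[\zeta_y=k]]^{1/2}$. The square roots of the two lines differ by at most the square root of the part of $\cD_{xy}$ with $\xi_y=k$. Taking $\ell^2$ norms in $k$, with $I_t$ formed from $g_y$, we get
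\[
\sqrt{I_t(\omega_y)}\le\sqrt{\cD_{xy}}+\sqrt{\nu[\chi^2]}.
\]
Let $D'=D-\sigma^2$, so that $D'\ge D/2\ge\sigma^2$. Since $(\sigma^2/D)\sum_{y\ne x}\sigma_y^2\cD_{xy}\le\kappa$, the Cauchy--Schwarz inequality gives
\[
\sum_{y\ne x}\sigma_y^2\sqrt{\cD_{xy}}\le D'\sqrt{2\kappa}/\sigma.
\]
Now apply Proposition \ref{prop:response} to each $\omega_y$, whose mass is $\nu[\beta^2]$, and sum over $y\ne x$. The conservation law and \eqref{eq:z} give $\sum_{y\ne x}(\zeta_y-\rho_y)=\rho-1-\zeta_x$. Therefore
\[
\nu\big[\beta(\zeta_x)^2(\rho-1-\zeta_x)\big]\ge D'\Big(c_1t\,\nu[\beta^2]-C_1\sqrt{\nu[\beta^2]}\,\big(\sqrt{2\kappa}/\sigma+\sqrt{\nu[\chi^2]}\big)\Big).
\]
Under the proviso in \eqref{eq:free}, the left-hand side is at most $\frac12c_1tD'\nu[\beta^2]$. The claim follows.

\medskip
\noindent\emph{Step 2: small variance.} Suppose that $\sigma\le1/2$. Then $\rho\le\sigma^2<1$ and $\rho\,g(1)=g(\rho)\ge1$, so $g(1)\ge\sigma^{-2}$. Take $\beta\equiv1$ on $\N$ and $1+t=1/\sigma$. Then $\sigma t\ge1/2$ and $\sigma^2\chi(i)^2=\I[i=0]\le U(i)$. So \eqref{eq:free} gives $1\le C\kappa$.

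From now on $\sigma>1/2$. Put $k_0=\lfloor\rho\rfloor$ and $\ell=\lceil e/p(k_0)\rceil$. By Lemma \ref{lem:size}(i) and \eqref{eq:BMM}, $\ell\asymp\sigma$. By Lemma \ref{lem:size}(iv), $g(k_0+1)\ge1$.

\medskip
\noindent\emph{Step 3: the range $\zeta_x\le k_0+2\ell$.} For $i\ge-1$, define
\[
b(i)=\Big(1-\sum_{k=i+1}^{k_0}\sqrt{\Delta g(k)}\Big)_+.
\]
This function is nondecreasing and equals $1$ for $i\ge k_0$. If $0\le i\le k_0$ and $b(i-1)>0$, then
\begin{equation}\label{eq:ramp}
1-g(i)\le\sum_{k=i}^{k_0}\Delta g(k)\le\sqrt{\Delta g(i)}\sum_{k=i}^{k_0}\sqrt{\Delta g(k)}\le\sqrt{\Delta g(i)}.
\end{equation}
Since also $b(i)-b(i-1)\le\sqrt{\Delta g(i)}$, we obtain
\begin{equation}\label{eq:ramp2}
\Big(b(i)-\sqrt{g(i)}\,b(i-1)\Big)_+\le2\sqrt{\Delta g(i)}\qquad(i\ge0).
\end{equation}
Indeed, for $i\le k_0$ this follows from \eqref{eq:ramp}, and for $i>k_0$ the left-hand side vanishes.

Let $i_0$ be the least $i\ge0$ with $b(i)>0$, and let $j_0=k_0-i_0$. We check that $j_0+1\le\ell$. This is clear if $j_0=0$. Otherwise, for $1\le j\le j_0$, concavity and $b(i_0)>0$ give $j\sqrt{\Delta g(i_0+j)}<1$. Thus $g(i_0+j)\ge1-1/j$ by \eqref{eq:ramp}. Iterating $p(i-1)=g(i)p(i)$ gives $p(i_0+j)\ge(j/j_0)\,p(k_0)$. Summing over $j$, we find $j_0+1\le2/p(k_0)\le\ell$.

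Take $t=2\ell/(c_1\sigma^2)\asymp1/\sigma$ and $\beta(i)=b(i)(1+t)^{-(i-i_0)}$ for $i\ge0$. Where $\beta(i)>0$ we have $\rho-1-i\le j_0\le\ell$, so the proviso in \eqref{eq:free} holds. By \eqref{eq:ramp2}, $\sigma^2\chi^2\le4(1+t)^2U\le CU$. Hence $\nu[\beta^2]\le C\kappa$.

Now let $0\le i\le k_0+2\ell$. If $b(i)\ge1/2$, then $\beta(i)\ge\frac12e^{-3\ell t}\ge c$. If $b(i)<1/2$, put $i'=\max(i,i_0-1)$. Then $b(i')<1/2$, so
\[
\frac12<\sum_{k=i'+1}^{k_0}\sqrt{\Delta g(k)}\le\ell\sqrt{\Delta g(i)},
\]
and therefore $U(i)\ge c$. In both cases $\beta(i)^2+U(i)\ge c$. Consequently
\begin{equation}\label{eq:low}
\nu(\zeta_x\le k_0+2\ell)\le C\kappa.
\end{equation}

\noindent\emph{Step 4: the remaining range.} We have $g(k_0+\ell)>1+1/\ell$. Otherwise $p(k_0+j)\ge p(k_0)/e\ge1/\ell$ for $0\le j\le\ell$, which is impossible. Take
\[
(1+t)^2=1+1/\ell,\qquad\beta(i)=\min\{1,(i-k_0-\ell)_+/\ell\}.
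\]
Then $\sigma t\asymp1$, the proviso in \eqref{eq:free} holds, and $\chi(i)\le(2/\ell)\,\I[i\le k_0+2\ell]$. By \eqref{eq:free} and \eqref{eq:low},
\[
\nu(\zeta_x>k_0+2\ell)\le\nu[\beta^2]\le C\kappa.
\]
Adding this to \eqref{eq:low} gives $1\le C\kappa$.
\end{proof}

We pass from one additional particle to the whole system through a Bochner identity of the type used in \cite{BCDP}. The additional particle plays the role of a discrepancy in the coupling of \cite{Morris}.

\begin{thm}[Upper variance bound]\label{thm:upper}
For all $f:\Omega_m\to\R$, we have $\Var_{\mu_m}[f]\le C\,\cD_m(f)$.
\end{thm}

\begin{proof}
Let $f$ be nonconstant with $-Lf=\theta f$. We must show that $\theta\ge c$. For $\zeta\in\Omega_{m-1}$, put
\[
F_x(\zeta)=f(\zeta+\delta_x),\qquad\bar F=\frac1D\sum_x\sigma_x^2F_x,\qquad G_x=F_x-\bar F.
\]
The $G_x$ do not all vanish, and $\sum_x\sigma_x^2G_x=0$. Splitting the rate at $x$ as $g_x(\zeta_x+1)=g_x(\zeta_x)+\Delta g_x(\zeta_x)$ gives
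\[
-\theta F_x(\zeta)=(Lf)(\zeta+\delta_x)=LF_x(\zeta)-U_x(\zeta_x)G_x(\zeta).
\]
Multiply by $\sigma_x^2G_x$, sum over $x$ and integrate. The terms containing $\bar F$ cancel, and we are left with
\[
\theta\sum_x\sigma_x^2\,\mu_{m-1}[G_x^2]=\sum_x\sigma_x^2\Big(\cD_{m-1}(G_x)+\mu_{m-1}[U_xG_x^2]\Big).
\]
Every summand on the right is nonnegative, and Proposition \ref{prop:escape} applies to every site with $\sigma_x^2\le D/2$. There is at most one other site, say $x_*$. For it, the Cauchy--Schwarz inequality gives
\[
\sigma_{x_*}^2G_{x_*}^2=\frac1{\sigma_{x_*}^2}\Big(\sum_{y\ne x_*}\sigma_y^2G_y\Big)^2\le\sum_{y\ne x_*}\sigma_y^2G_y^2.
\]
So the sites covered by Proposition \ref{prop:escape} account for at least half of the sum on the left, and $\theta\ge c$.
\end{proof}

Combining the two variance bounds gives the main result.

\begin{thm}[One-particle formula]\label{thm:main}
There are universal constants $c,C>0$ with the following property. Let $P$ be irreducible, let every $r_x$ satisfy Assumption A, let $m\ge1$, and define $z$ by \eqref{eq:z}. Let $\lambda_1$ be the Poincar\'e constant of the random walk on $V$ with jump rates $z\pi(x)P(x,y)/\sigma_x^2$, that is,
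\begin{equation}\label{eq:lambda1}
\lambda_1=\min_{a\text{ nonconstant}}\frac{\cE_1(a)}{Q(a)},\qquad
\cE_1(a)=\frac z2\sum_{x,y}\pi(x)P(x,y)(a_x-a_y)^2.
\end{equation}
Then
\[
c\,\lambda_1\le\lambda(P,r,m)\le C\,\lambda_1.
\]
\end{thm}

\begin{proof}
The walk has invariant law $\sigma_x^2/D$, which gives the expression \eqref{eq:lambda1}. Substitute $r_x=z\pi(x)g_x$ and \eqref{eq:W} in \eqref{eq:model}. As in \cite{HS}, this yields
\[
\cE(f)=\sum_{\zeta\in\Omega_{m-1}}W_m(\zeta)\,\cE_1(\nabla f(\zeta)).
\]
Hence $\cE(f)\ge\lambda_1\cD_m(f)\ge c\lambda_1\Var_{\mu_m}[f]$ by Theorem \ref{thm:upper}.

Conversely, let $a$ attain the minimum in \eqref{eq:lambda1} and take $f(\eta)=\sum_xa_x\eta_x$. Then $\cE(f)=\varphi\,\cE_1(a)\le C\lambda_1Q(a)$, while $\Var_{\mu_m}[f]\ge cQ(a)$ by Proposition \ref{prop:lower}.
\end{proof}

In particular, linear observables determine the gap up to a universal factor. This can be stated without reference to any dynamics.

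\begin{cor}[An inequality of Kannan--Lov\'asz--Simonovits type]\label{cor:KLS}
Let $\Sigma$ be the covariance matrix of $\mu_m$. For all $f:\Omega_m\to\R$,
\[
\Var_{\mu_m}[f]\le C\,\mu_{m-1}\big[\langle\nabla f,\Sigma\nabla f\rangle\big].
\]
\end{cor}

\begin{proof}
Apply Theorem \ref{thm:upper}, the bound $\varphi\le C$, and Proposition \ref{prop:lower} with $a=\nabla f(\zeta)$.
\end{proof}

\section{About the one-particle walk}\label{sec:walk}

To evaluate $\lambda_1$, one solves the scalar equation \eqref{eq:z} and then an eigenvalue problem of size $n$. For independent particles, $r_x(k)=k\,r_x(1)$, the walk is the motion of one of them. In general it depends on $m$ through the variances. In the examples below, implicit constants may depend on the fixed parameters of the example.

\subsection{Single-server networks}

Example \ref{ex:geo} gives the following special case of Theorem \ref{thm:main}.

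\begin{cor}[Constant rates]\label{cor:single}
Suppose that $r_x(k)=r_x>0$ for all $k\ge1$. Define the utilizations $u_x=z\pi(x)/r_x\in(0,1)$ by $\sum_xu_x/(1-u_x)=m$. Then $\lambda$ is within universal factors of the Poincar\'e constant of the walk with jump rates
\[
r_x(1-u_x)^2P(x,y).
\]
\end{cor}

For the rate-one process driven by simple random walk on any connected graph, $u_x$ is proportional to the degree of $x$. On a regular graph $1-u_x=(1+m/n)^{-1}$, and we recover the estimate in Theorem \ref{thm:HS}. A single defect can change the order of the gap.

\begin{exm}[One slow site]
Let $P$ be simple random walk on the torus $(\mathbb Z/R\mathbb Z)^d$, so that $n=R^d$. Give every site rate $1$, except the origin, which has rate $\theta<1$. Let $R\to\infty$ with $m/n\to\varrho>0$, and put $\varrho_c=\theta/(1-\theta)$.

If $\varrho<\varrho_c$, all variances are of order one, so $\lambda\asymp R^{-2}$. If $\varrho>\varrho_c$, then $\sigma_0^2\asymp n^2$ while the other variances are of order one. Hence $Q(a)\asymp\sum_x(a_x-a_0)^2$, and $\lambda$ has the order of the principal eigenvalue of the walk killed at the origin. Its inverse is comparable to the mean hitting time of the origin \cite{AF}, so
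\[
\lambda^{-1}\asymp R^2\quad(d=1),\qquad R^2\log R\quad(d=2),\qquad R^d\quad(d\ge3).
\]
\end{exm}

\subsection{Mean-field routing}

\begin{cor}[Complete graph]\label{cor:mf}
Let $P(x,y)=1/n$ and $\sigma_*^2=\max_x\sigma_x^2$. Then
\[
\lambda\asymp\frac{z/n}{\min(\sigma_*^2,\,D-\sigma_*^2)}.
\]
\end{cor}

\begin{proof}
Here $\cE_1(a)$ is $z/n$ times the squared distance from $a$ to the constants, so $\lambda_1=(z/n)/\|Q\|$. The form $Q$ is a graph Laplacian. Its norm therefore lies between one and two times its largest diagonal entry, which is $\sigma_*^2(D-\sigma_*^2)/D$.
\end{proof}

\begin{exm}[A continuum of slow sites]
Take $V=\{0,\dots,n-1\}$ and constant rates $r_x=1+(x/n)^\theta$, with $0<\theta<1$. This is a deterministic version of the disorder in \cite{Evans,KF}. Let $m/n\to\varrho>0$. With $y=z/n<1$, we have $\rho_x=y/(r_x-y)$ and $\sigma_x^2=yr_x/(r_x-y)^2$. The critical density is $\varrho_c=\int_0^1s^{-\theta}\,\mathrm ds=1/(1-\theta)$.

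If $\varrho<\varrho_c$, then $y$ stays away from $0$ and $1$, and $\lambda\asymp1$. If $\varrho>\varrho_c$, then $1-y\asymp1/n$. Thus $\sigma_0^2\asymp n^2$, and $\sigma_x^2\asymp(n/x)^{2\theta}$ for $x\ge1$. Corollary \ref{cor:mf} gives
\[
\lambda^{-1}\asymp n\quad(\theta<\tfrac12),\qquad n\log n\quad(\theta=\tfrac12),\qquad n^{2\theta}\quad(\theta>\tfrac12).
\]
The condensed phase therefore has a second, dynamical, transition at $\theta=1/2$.
\end{exm}

\subsection{Scope of the formula}

For nonreversible $P$, Theorem \ref{thm:main} identifies the order of the best constant in the semigroup bound $\Var_{\mu_m}[P_tf]\le e^{-2\lambda t}\Var_{\mu_m}[f]$. The eventual rate of decay may be larger. We have not tried to optimize $c$ and $C$.

Concavity is used in an essential way in Lemma \ref{lem:zero}. A rate function that is only nondecreasing can produce a long exponential tail to the left of the mean, and the lemma then fails. We do not know whether linear observables determine the gap, up to a universal factor, for all site-dependent nondecreasing rates.

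\appendix
\section{Proofs from Section \ref{sec:size}}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:size}]
Jensen's inequality gives $g(\rho)\ge\E[g(X)]=1$. Hence $g(k_0+1)\ge1$, and $p$ is nonincreasing from $k_0$ onwards. Put
\[
S(k)=\Pb(X\ge k),\qquad H(k)=\frac{\Pb(X>k)}{p(k)}=\sum_{i\ge1}\frac1{g(k+1)\cdots g(k+i)},\qquad H=H(k_0).
\]
The function $H(k)$ is nonincreasing and $S(k+1)/S(k)=H(k)/(1+H(k))$. So $\log S$ is concave.

(i) Since $\Pb(S(X)\le u)\le u$, we have $\E[\log S(X)]\ge-1$. Jensen's inequality for the linear interpolation of $\log S$ gives $S(k_0)\ge1/e$. Given $X\ge k_0$, the largest atom of $X$ is $1/(1+H)$. By \eqref{eq:BMM},
\begin{equation}\label{eq:H}
\sigma^2\ge S(k_0)\,\Var[X\mid X\ge k_0]\ge\frac{H(1+H)}{12e}.
\end{equation}
Thus $p(k_0)=S(k_0)/(1+H)\ge c/(1+\sigma)$.

(ii) For $k\ge k_0$,
\[
\tau(k)=(k+1-\rho)H(k)+\frac1{p(k)}\sum_{j>k}H(j)p(j)\le(k+1-k_0)H+H^2.
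\]
By Proposition \ref{prop:mono}, it follows that $\tau(k)\le H(1+H)+H(k-k_0)_+$ for all $k$. The variable $(X-k_0)_+$ is stochastically dominated by a geometric variable of mean $H$, so its second moment is at most $H(1+2H)$. Hence $\E[\tau^2]\le6H^2(1+H)^2$. Both claims now follow from \eqref{eq:H}.

(iii) Let $s=1/g(1)$, so that $p(k)\le s^k$. If $s\le1/2$, then $\sigma^2\le\sum_kk^2s^k\le12s$. If $s>1/2$, there is nothing to prove.

(iv) The lower bound was shown above. If $\rho<1$, then $\sigma^2\ge\rho$ and (iii) give $g(\rho)=\rho\,g(1)\le12$. Markov's inequality gives $\Pb(X\le2\rho)\ge1/2$, so $M:=M(X)\ge1/(4\rho+2)$ for every $\rho$. Thus $g(\rho)\le1+CM$ in this case. If $\rho\ge1$, then
\[
g(k_0)S(k_0)\le\E[g(X);X\ge k_0]=S(k_0)+p(k_0-1),
\]
so $g(k_0)\le1+eM$. Also $1/k_0\le10M$. By concavity, $g(\rho)\le g(k_0)(1+1/k_0)\le1+CM$. In both cases we conclude with \eqref{eq:BMM}.
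\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:tilt}]
As functions of $\log\gamma$, the mean $\rho_\gamma$ has derivative $\sigma_\gamma^2$, and the derivative of $\sigma_\gamma^2$ is the third cumulant. By Lemma \ref{lem:rep},
\[
\E[(X-\rho)^3]=\E\big[\tau(X)(2(X-\rho)+1)\big]=\sigma^2+2\,\Cov[\tau(X),X].
\]
The last covariance lies in $[0,C\sigma^3]$, by Proposition \ref{prop:mono} and Lemma \ref{lem:size}(ii). Applying this to $g/\gamma$, we get
\[
1\le\frac{\mathrm d\log\sigma_\gamma^2}{\mathrm d\log\gamma}\le1+C\sigma_\gamma.
\]
The lower bound gives $\sigma_\gamma^2\ge\gamma\sigma^2$, and (i) follows by integration.

Since $\rho_\gamma\to\infty$ as $\gamma\uparrow\sup g$, the variance $\sigma_\gamma^2$ reaches $2\sigma^2$ at some $\gamma<\sup g$. This is immediate from the lower bound if $\sup g=\infty$. By the upper bound, it cannot happen before $\log\gamma=c/(1+\sigma)$. This proves (ii).

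For (iii), put $\gamma=1+s$. The claim is trivial if $\gamma\ge\sup g$. Otherwise, by (i) and by Lemma \ref{lem:size}(iv) applied to $g/\gamma$,
\[
g(\rho+s\sigma^2)\le g(\rho_\gamma)\le\gamma\Big(1+\frac{C}{1+\sigma_\gamma}\Big)\le\gamma\Big(1+\frac{C}{1+\sigma}\Big).\qedhere
\]
\end{proof}

\end{document}
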